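# Essentially non-branching CD(K,N) spaces are semi-locally simply connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. Wang proved that small loops in an RCD\*(K,N) space contract in small balls. We remove the Riemannian hypothesis: the same conclusion holds in every essentially non-branching CD(K,N) space with N finite. No non-collapsing assumption and no assumption on tangent cones is needed. By a related argument, we show that the isometry group of every essentially non-branching MCP(K,N) space is a Lie group.

## 1. Introduction

Throughout, $(X,d)$ is a proper geodesic space and $m$ is a Borel measure of full support that is finite on bounded sets. We take $K\in\mathbb R$ and $1<N<\infty$. For complete separable CD(K,N) spaces of full support, being proper and geodesic is automatic [St].

### Previous results

Sormani and Wei [SW1, SW2] proved that Ricci limit spaces have universal covers. Mondino and Wei [MW] extended this to RCD\*(K,N) spaces. Semi-local simple connectedness was proved by Pan and Wei [PW] for non-collapsed Ricci limits, and by Wang for all Ricci limits [W1] and then for RCD\*(K,N) spaces [W2]. To my knowledge, [W2] is still the most general result under a synthetic lower Ricci bound alone. It is the form used in recent work such as [T].

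The proof in [W2] rests on the stability theorem of [MW]. That theorem uses the Abresch–Gromoll inequality and the existence of points with Euclidean tangent cones. Both depend on infinitesimal Hilbertianity, the "R" in RCD. Without it, semi-local simple connectedness has had to be assumed, as in [BS, §7].

The situation for isometry groups is similar. They are Lie groups for RCD\* spaces [GS, So]. Sosa [So] also proved this for essentially non-branching MCP spaces whose tangent cones are almost everywhere Euclidean, or belong to certain other well-behaved classes.

### New results

**Theorem A.** *Let $(X,d,m)$ be an essentially non-branching CD(K,N) or CD\*(K,N) space. For every $p\in X$ and $R>0$ there is $r>0$ such that every loop in $B_r(p)$ is contractible in $B_R(p)$. In particular, $X$ is semi-locally simply connected.*

RCD\* spaces are essentially non-branching [RS], so Theorem A contains the main theorem of [W2]. The class of spaces is strictly larger. For example, it contains all complete reversible Finsler manifolds with $\mathrm{Ric}_N\ge K$ [O].

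**Corollary B.** *Let $X$ be as in Theorem A.*

1. *$X$ has a simply connected universal cover, which is an essentially non-branching CD(K,N) space.*
2. *If $K>0$, then $\pi_1(X)$ is finite. If $K=0$, its finitely generated subgroups have polynomial growth of degree at most $N$.*
3. *If $X$ is compact, then $\pi_1(X)$ is finitely presented. If moreover compact length spaces $X_i$ converge to $X$ in the Gromov–Hausdorff sense, then $\pi_1(X_i)$ surjects onto $\pi_1(X)$ for large $i$.*

**Theorem C.** *The isometry group of an essentially non-branching MCP(K,N) space is a Lie group.*

Both theorems fail for $N=\infty$. Consider the torus $\prod_k\mathbb R/2^{-k}\mathbb Z$ with the $\ell^2$ metric and Haar measure. It is a limit of flat tori, hence an RCD$(0,\infty)$ space. It has arbitrarily small essential loops and arbitrarily small groups of isometries.

Theorem C also fails without essential non-branching, by an example in [So]. I do not know whether Theorem A holds for branching CD spaces, or for essentially non-branching MCP spaces.

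### Idea of the proof

Suppose the sheets of a cover of a ball are everywhere very close together. For points $x,z$ in the base, consider a geodesic from a lift of $x$ to the *second-nearest* lift of $z$. One half of it projects to a minimizing geodesic, say the half starting at $x$.

The projected midpoint is almost a midpoint of $x$ and $z$. By non-branching, it is almost never an exact midpoint of $x$ and any point of the ball. Thus approximate midpoints that are not exact midpoints occupy a definite amount of measure. This contradicts continuity of measure.

This argument, in Section 4, is the main new step. Its first step is a variant of Sormani's halfway lemma [Sor]. Section 3 adapts the local-to-global method of [St, BS] to incomplete covers. The passage from covers to homotopies in Section 5 follows [W2].

## 2. Tools from optimal transport

A *geodesic* is a minimizing constant-speed path $\gamma:[0,1]\to Z$ in a metric space $Z$. We write $|\gamma|$ for its length and $e_t(\gamma)=\gamma_t$.

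Call a family $\mathcal G$ of geodesics *monotone* if
$$\sum_i d(\gamma^i_0,\gamma^i_1)^2\le\sum_i d(\gamma^i_0,\gamma^{\sigma(i)}_1)^2$$
for all finite lists $\gamma^i\in\mathcal G$ and all permutations $\sigma$. A family with a common starting point, or a common endpoint, is monotone.

Monotonicity is preserved when all geodesics are restricted to an interval $[s,t]$ and reparametrized. To see this, sum over $i$ the inequality
$$d(\gamma^i_0,\gamma_1^{\sigma(i)})^2\le s|\gamma^i|^2+\frac{d(\gamma^i_s,\gamma_t^{\sigma(i)})^2}{t-s}+(1-t)|\gamma^{\sigma(i)}|^2 .$$

A probability measure $\nu$ on geodesics is an *optimal plan* if $(e_0,e_1)_\#\nu$ is an optimal coupling for the cost $d^2$. This holds whenever $\nu$ is concentrated on a bounded monotone family [V, Theorem 5.10]. We write $\mu_t=(e_t)_\#\nu$. We say $\nu$ is *given by a map* if $\gamma$ is $\nu$-almost surely a Borel function of $\gamma_0$.

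The space $X$ is *essentially non-branching* if every optimal plan with $\mu_0,\mu_1\ll m$ is concentrated on a set in which no two distinct geodesics agree on an initial interval.

For such spaces, CD(K,N) and CD\*(K,N) are equivalent [CMi, L], and they imply MCP(K,N). The proof of Theorem A uses only the following two consequences of the curvature condition.

**Fact 1** (Cavalletti–Mondino [CMo, Theorem 1.1]). *Let $X$ be essentially non-branching and MCP(K,N). Let $\mu_0,\mu_1$ be probability measures with finite second moments and $\mu_0\ll m$. Then there is a unique optimal plan between them. It is given by a map, and $\mu_t\ll m$ for all $t<1$.*

For a finite, compactly supported measure $\mu=\rho m$, set
$$S(\mu)=\int\rho^{1-1/N}\,dm.$$
Fix $\kappa>0$ with $K\ge-N\kappa^2$.

**Fact 2.** *Let $X$ be as in Theorem A. Let $\nu$ be an optimal plan with compactly supported marginals $\mu_0,\mu_1\ll m$, concentrated on geodesics of length at most $\theta$. Then*
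$$2\cosh(\kappa\theta/2)\,S(\mu_{1/2})\ge S(\mu_0)+S(\mu_1).\tag{1}$$

This follows from the defining inequality of CD\*(K,N) at time $1/2$ [BS], because the distortion coefficient satisfies $\sigma^{(1/2)}_{K,N}(s)\ge 1/(2\cosh(\kappa s/2))$. The definition gives the inequality for some optimal plan, and Fact 1 says there is only one. By homogeneity, (1) also holds for positive multiples of $\nu$.

Say that a metric space with a Radon measure has *property (T)* if every probability measure on a compact monotone family, with absolutely continuous initial marginal, is given by a map. By Fact 1, essentially non-branching MCP spaces have property (T).

**Lemma 2.1.** *In a space with property (T), let $\mathcal G$ be a compact monotone family. Then almost every point is the starting point of at most one member of $\mathcal G$.*

*Proof.* Suppose not. Since $\mathcal G$ has a countable base, there are disjoint compact sets $\mathcal G_1,\mathcal G_2\subset\mathcal G$ such that $A=e_0(\mathcal G_1)\cap e_0(\mathcal G_2)$ has positive measure. By measurable selection, the normalized measure on $A$ lifts to a probability measure $\nu_i$ on each $\mathcal G_i$. Then $(\nu_1+\nu_2)/2$ is not given by a map. ∎

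In an essentially non-branching MCP space, Lemma 2.1 has two consequences.

* **(U1)** For each $x$, the set $Z_x$ of points joined to $x$ by more than one geodesic is null.
* **(U2)** For $a\ne b$, the bisector $\{y:d(y,a)=d(y,b)\}$ is null.

For (U1), use the geodesics of length at most $L$ ending at $x$. For (U2), use those of length at most $L$ from the bisector to $\{a,b\}$. Both families are compact and monotone, and $L$ is arbitrary.

## 3. Transport in covers of open sets

In Sections 3–5, $X$ is as in Theorem A.

Let $U\subset X$ be open and connected. Let $\pi:Y\to U$ be a connected normal cover with deck group $G$. Define $\tilde d(y,y')$ as the infimum of the lengths of $\pi\circ\alpha$, over paths $\alpha$ from $y$ to $y'$. Then $\pi$ is 1-Lipschitz, and it maps sufficiently small balls isometrically onto balls of $X$.

Let $\tilde m$ be the measure on $Y$ that agrees locally with $m$. We have $m(\pi A)\le\tilde m(A)$, with equality if $\pi$ is injective on $A$. Images and preimages of null sets are null. The group $G$ acts freely by measure-preserving isometries, and it is transitive on each fibre.

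The space $Y$ need not be complete, but we have the following.

* **(C)** If $\bar B_{s'}(\pi o)\subset U$ and $s<s'$, then $\bar B_s(o)$ is compact and each of its points is joined to $o$ by a geodesic.

Indeed, the $s'$-Lipschitz paths $[0,1]\to X$ starting at $\pi o$ form a compact set of paths in $U$. Path lifting is continuous, so the $s'$-Lipschitz paths in $Y$ starting at $o$ also form a compact set. Both assertions follow.

**Lemma 3.1.** *The space $(Y,\tilde d,\tilde m)$ has property (T). Moreover, let $\mathcal G$ be a compact monotone family of geodesics in $Y$ of length at most $L$, where $L>0$. Then*
$$\tilde m(e_{1/2}\mathcal G)\ge \bigl(2\cosh(\kappa L/2)\bigr)^{-N}\,\tilde m(e_0\mathcal G).\tag{2}$$

The constant in (2) does not depend on the cover.

*Proof.* Let $\nu$ be a probability measure on $\mathcal G$ with $\mu_0\ll\tilde m$. The union $C$ of the images of the geodesics in $\mathcal G$ is compact. Choose $\varrho>0$ such that $\pi$ is isometric on $B_\varrho(y)$ for every $y\in C$. Partition $C$ into finitely many nonempty Borel sets $C_a$ of diameter less than $\varrho/2$, and pick $y_a\in C_a$.

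Take an even integer $n>\max\{2,4L/\varrho\}$. Let $\nu^{k,a}$ be the restriction of $\nu$ to $\{\gamma:\gamma_{k/n}\in C_a\}$. These geodesics stay in $B_\varrho(y_a)$ for $|t-k/n|\le2/n$. Restrict them to any subinterval of this time range and project to $X$. Distances are preserved, so the resulting family is monotone. Hence $\nu^{k,a}$ yields a multiple of an optimal plan in $X$. We use this observation three times.

*Absolute continuity.* Suppose $\mu_{k/n}\ll\tilde m$ and $k\le n-2$. Apply Fact 1 to each $\nu^{k,a}$ on $[k/n,(k+2)/n]$, and sum over $a$. This gives $\mu_{(k+1)/n}\ll\tilde m$. By induction, $\mu_{k/n}\ll\tilde m$ for all $k\le n-1$.

*Property (T).* For $k\le n-1$, apply Fact 1 to each $\nu^{k,a}$ on $[k/n,(k+1)/n]$. It shows that the restriction of $\gamma$ to this interval is almost surely a Borel function of $\gamma_{k/n}$. By induction, $\gamma$ is almost surely a Borel function of $\gamma_0$.

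*The volume bound.* Define $S$ on $Y$ using $\tilde m$, and put $S_k=S(\mu_{k/n})$ for $k\le n-1$. For $1\le k\le n-2$, apply (1) to each $\nu^{k,a}$ on $[(k-1)/n,(k+1)/n]$, and sum over $a$.

At time $k/n$ the pieces are concentrated on the disjoint sets $C_a$, so their values of $S$ add up to exactly $S_k$. At the other two times we use subadditivity of $\rho\mapsto\rho^{1-1/N}$. With $\vartheta=\kappa L/n$, we obtain
$$2\cosh(\vartheta)\,S_k\ge S_{k-1}+S_{k+1}.$$

The sequence
$$u_k=S_0\,\frac{\sinh((n-1-k)\vartheta)}{\sinh((n-1)\vartheta)}$$
satisfies the corresponding equality, with $u_0=S_0$ and $u_{n-1}=0\le S_{n-1}$. Since $\cosh\vartheta>1$, the sequence $S_k-u_k$ cannot have a negative interior minimum. Thus $S_k\ge u_k$. Taking $k=n/2$ and letting $n\to\infty$ gives
$$S(\mu_{1/2})\ge \frac{S(\mu_0)}{2\cosh(\kappa L/2)}.$$

If $\tilde m(e_0\mathcal G)>0$, use measurable selection to choose $\nu$ so that $\mu_0$ is the normalized measure on $e_0\mathcal G$. Then $S(\mu_0)=\tilde m(e_0\mathcal G)^{1/N}$. Hölder's inequality gives $S(\mu_{1/2})\le\tilde m(e_{1/2}\mathcal G)^{1/N}$. This proves (2). ∎

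## 4. The second-nearest lift

Fix $p\in X$ and put
$$U=B_{10}(p),\qquad B=\bar B_1(p),\qquad c=(2\cosh2\kappa)^{-N}.$$

Let $\pi:Y\to U$ be a connected normal cover. By (C), closed balls of radius $4$ centred over $B$ are compact. By Lemma 3.1, inequality (2) holds with constant $c$ for families of geodesics of length at most $4$.

Every geodesic of $X$ with endpoints in $\bar B_3(p)$ lies in $U$, and its lifts are geodesics. So for $x,y\in\bar B_3(p)$ and any lifts $\tilde x,\tilde y$,
$$d(x,y)=\min_{g\in G}\tilde d(\tilde x,g\tilde y).\tag{3}$$

For $s\ge0$, define the set of approximate midpoint pairs
$$E^s=\Bigl\{(x,y)\in B\times X:\ \max\{d(x,y),d(y,z)\}\le\tfrac12\bigl(d(x,z)+s\bigr)\text{ for some }z\in B\Bigr\}.$$
These sets are compact, and they decrease to $E^0$ as $s\downarrow0$. We can therefore fix $\varepsilon\in(0,1]$ such that
$$(m\otimes m)(E^\varepsilon\setminus E^0)<\tfrac c2\,m(B)^2.\tag{4}$$
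This choice is made in $X$ and involves no cover. For $E\subset X\times X$ we write $E_x=\{y:(x,y)\in E\}$.

**Proposition 4.1.** *For every connected normal cover $Y\to U$, there is a point $z\in B$ whose distinct lifts are at distance greater than $\varepsilon$ from each other.*

*Proof.* Suppose not. Since $G$ is transitive on fibres, every lift of every $z\in B$ then has another lift of $z$ within distance $\varepsilon$.

For $x,z\in B$, define the distance to the second-nearest lift:
$$\ell(x,z)=\min_{g\ne h}\ \max\{\tilde d(\tilde x,g\tilde z),\ \tilde d(\tilde x,h\tilde z)\}.$$
By (3) and our assumption,
$$d(x,z)\le\ell(x,z)\le d(x,z)+\varepsilon\le3.\tag{5}$$
The minimum is attained because each fibre meets $\bar B_4(\tilde x)$ in a finite set. The expression is symmetric, independent of the chosen lifts, and 1-Lipschitz in each of $\tilde x,\tilde z$. So $\ell$ is a continuous symmetric function on $B\times B$.

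Call a geodesic $\gamma$ in $Y$ *good for $(x,z)$* if
$$\pi\gamma_0=x,\qquad\pi\gamma_1=z,\qquad|\gamma|=\ell(x,z),\qquad d(x,\pi\gamma_{1/2})=\tfrac12|\gamma|.$$
The last condition says that the first half of $\gamma$ projects to a minimizing path in $X$.

Let $P\subset B\times B$ be the set of pairs that have a good geodesic. Fix a lift $\tilde p$ of $p$. After a deck transformation, any good geodesic starts in $\bar B_1(\tilde p)$ and lies in $\bar B_4(\tilde p)$. So $P$ is compact, by the Arzelà–Ascoli theorem.

**Step 1: $(m\otimes m)(P)\ge\frac12m(B)^2$.**

It suffices to show that for all $x,z\in B$, one of $(x,z)$ and $(z,x)$ lies in $P$. Write $\ell=\ell(x,z)$. Choose lifts with $\tilde d(\tilde x,\tilde z)=\ell$ and a geodesic $\gamma$ between them. Put $\tilde y=\gamma_{1/2}$ and $y=\pi\tilde y$.

Suppose neither $\gamma$ nor its reverse is good. Then $d(x,y)<\ell/2$ and $d(y,z)<\ell/2$. By (3), there are $g,h\in G$ with
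$$\tilde d(\tilde x,g\tilde y)<\ell/2,\qquad\tilde d(\tilde y,h\tilde z)<\ell/2.$$
Here $h\neq e$, because $\tilde d(\tilde y,\tilde z)=\ell/2$. So $g\tilde z$ and $gh\tilde z$ are distinct. By the triangle inequality through $g\tilde y$, both are at distance less than $\ell$ from $\tilde x$. This contradicts the definition of $\ell$.

**Step 2: $m(E^\varepsilon_x\setminus E^0_x)\ge c\,m(P_x)$ for every $x\in B$.**

Fix a lift $\tilde x$ and a compact set $A\subset P_x\setminus Z_x$, where $Z_x$ is the null set from (U1). Let $\mathcal G$ be the compact family of geodesics that start at $\tilde x$ and are good for $(x,z)$ for some $z\in A$. Then $\pi(e_1\mathcal G)=A$.

Put $W=e_{1/2}\mathcal G$. The reversed family is monotone, so Lemma 3.1 gives
$$\tilde m(W)\ge c\,\tilde m(e_1\mathcal G)\ge c\,m(A).$$
We check three properties of $\pi W$.

*(a) $m(\pi W)=\tilde m(W)$.* Each point of $W$ is the endpoint of the lift, from $\tilde x$, of a geodesic of $X$ starting at $x$. Therefore $\pi$ is injective on $W\setminus\pi^{-1}(Z_x)$, which has full measure in $W$.

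*(b) $\pi W\subset E^\varepsilon_x$.* This follows from (5), since $\pi$ is 1-Lipschitz.

*(c) $m(\pi W\cap E^0_x)=0$.* Let $\mathcal H$ consist of the reparametrized second halves of all geodesics of length at most $3$ starting at $\tilde x$. This family is compact and monotone.

Let $\gamma\in\mathcal G$ and $z=\pi\gamma_1$, and suppose that $y=\pi\gamma_{1/2}$ lies in $E_x^0$. Then $y$ is a midpoint of $x$ and some $z'\in B$. Follow $\pi\gamma$ from $x$ to $y$, and then follow a geodesic from $y$ to $z'$. Since $\gamma$ is good, the result is a geodesic of $X$, of length $2d(x,y)=|\gamma|$. Its lift $\eta$ from $\tilde x$ is a geodesic that agrees with $\gamma$ on $[0,1/2]$.

We claim that $\eta\ne\gamma$. Otherwise $\pi\gamma$ is a geodesic, so $\ell(x,z)=d(x,z)$. Two distinct lifts of $z$ are then at distance $d(x,z)$ from $\tilde x$. Geodesics to these lifts project to two distinct geodesics from $x$ to $z$, contrary to $z\notin Z_x$.

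Thus every point of $W\cap\pi^{-1}(E_x^0)$ is the starting point of two distinct members of $\mathcal H$. By Lemmas 3.1 and 2.1, such points form a null set. This proves (c).

Properties (a)–(c) give $m(E^\varepsilon_x\setminus E_x^0)\ge c\,m(A)$. Taking the supremum over $A$ proves Step 2.

Integrating Step 2 over $x\in B$ and using Step 1, we get
$$(m\otimes m)(E^\varepsilon\setminus E^0)\ge\tfrac c2\,m(B)^2.$$
This contradicts (4). ∎

**Proposition 4.2.** *There is an integer $M$ such that, for every connected normal cover $Y\to U$ and every lift $\tilde p$ of $p$,*
$$\#\{g\in G:\tilde d(\tilde p,g\tilde p)\le1\}\le M.$$

*Proof.* Take $z$ from Proposition 4.1 and a lift $\tilde z\in\bar B_1(\tilde p)$. For $s\le4$, apply Lemma 3.1 to all geodesics of length at most $s$ ending at $\tilde z$. This gives
$$\tilde m(\bar B_{s/2}(\tilde z))\ge c\,\tilde m(\bar B_s(\tilde z)).$$
Choose $j$ with $4\cdot2^{-j}\le\varepsilon/2$. Iterating,
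$$\tilde m(\bar B_{\varepsilon/2}(\tilde z))\ge c^j\,\tilde m(\bar B_4(\tilde z))>0.$$

If $\tilde d(\tilde p,g\tilde p)\le1$, then $\tilde d(\tilde z,g\tilde z)\le3$. The corresponding balls $\bar B_{\varepsilon/2}(g\tilde z)$ are disjoint, have equal measure, and lie in $\bar B_4(\tilde z)$. So there are at most $c^{-j}$ of them. ∎

## 5. Proofs of Theorem A and Corollary B

Keep $U=B_{10}(p)$. For $\delta>0$, let $\Lambda_\delta\subset\pi_1(U,p)$ be the subgroup generated by the *lassos* $\alpha\beta\alpha^{-1}$. Here $\beta$ is a loop in $U$ of diameter less than $\delta$, and $\alpha$ is a path in $U$ from $p$ to $\beta(0)$.

The subgroup $\Lambda_\delta$ is normal. It contains the subgroup generated by lassos subordinate to an open cover of $U$, so it corresponds to a connected normal cover $Y_\delta\to U$ [Sp, §2.5]. These are essentially the $\delta$-covers of [SW1]. Put $\Lambda=\bigcap_{\delta>0}\Lambda_\delta$.

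**Lemma 5.1.** *There is $r\in(0,1]$ such that every loop in $B_r(p)$ based at $p$ represents an element of $\Lambda$.*

*Proof.* We first show that all sufficiently short rectifiable loops at $p$ lie in $\Lambda$. Otherwise we can choose inductively numbers $1=\delta_0>\delta_1>\delta_2>\cdots$ and loops $\alpha_i$ at $p$ such that
$$\operatorname{length}(\alpha_i)<\delta_{i-1},\qquad[\alpha_i]\notin\Lambda_{\delta_i}.$$
For $i<j$ we have $[\alpha_j]\in\Lambda_{\delta_i}$, so $\alpha_i$ and $\alpha_j$ differ modulo $\Lambda_{\delta_i}$. Hence $\alpha_1,\dots,\alpha_{M+1}$ define distinct deck transformations of $Y_{\delta_{M+1}}$. Each moves the base point by at most $1$, contradicting Proposition 4.2.

Choose $r\le1$ such that all loops at $p$ of length less than $2r$ lie in $\Lambda$. In each $Y_\delta$, distinct lifts of $p$ are then at least $2r$ apart. The open $r$-balls around these lifts are disjoint and cover $\pi^{-1}(B_r(p))$. By connectedness, the lift of any loop in $B_r(p)$ based at $p$ stays in one of these balls. It is therefore closed, and the loop lies in $\Lambda_\delta$. ∎

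Let $D$ be a closed round disc in the plane. A *$\delta$-filling* of a loop $f:\partial D\to X$ is a continuous extension of $f$ to $D\setminus\bigcup_j\operatorname{int}D_j$, where:

* the $D_j$ are finitely many disjoint closed round discs in $\operatorname{int}D$, called *holes*;
* the image of each $\partial D_j$ has diameter less than $\delta$.

A disc with $k$ holes deformation retracts onto a wedge of $k$ lassos, and its outer boundary is homotopic to their product. By the homotopy extension property, a loop freely homotopic in $U$ to an element of $\Lambda_\delta$ therefore has a $\delta$-filling in $U$.

Rescaling $d$ changes only $K$, so the radius $10$ plays no special role. Lemma 5.1 thus gives:

**(∗)** *For every $p\in X$ and $R>0$ there is $r>0$ such that every loop in $B_r(p)$ has a $\delta$-filling in $B_R(p)$ for every $\delta>0$.*

**Proof of Theorem A.** Fix $p$ and $R$, and put $\eta_i=2^{-i-1}R$ for $i\ge1$. Apply (∗) at each point of the compact set $\bar B_R(p)$, with outer radius $\eta_i/2$. The Lebesgue number lemma gives $\delta_i\in(0,\eta_i)$ with the following property: every loop in $\bar B_R(p)$ of diameter less than $\delta_i$ has, for every $\delta>0$, a $\delta$-filling whose image has diameter at most $\eta_i$.

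Let $r=\delta_1/3$, and let $f$ be a loop in $B_r(p)$. At stage $1$, choose a $\delta_2$-filling of $f$ with image of diameter at most $\eta_1$. At stage $i\ge2$, extend the map into each existing hole by a $\delta_{i+1}$-filling of its boundary loop, with image of diameter at most $\eta_i$. All images stay within distance
$$r+\sum_i\eta_i<3R/4$$
of $p$, so the construction can always continue.

Let $f_i:D\to X$ be the stage-$i$ map, extended to each open hole by a constant equal to one of its values on that hole's boundary. These maps may be discontinuous. However, for every $w\in D$,
$$d(f_i(w),f_{i+1}(w))\le\eta_{i+1},\qquad\limsup_{w'\to w}d(f_i(w'),f_i(w))\le\delta_{i+1}.$$
By the first inequality, $f_i$ converges uniformly to a map $D\to\bar B_{3R/4}(p)$. By the second, the limit is continuous. It extends $f$, so $f$ is contractible in $B_R(p)$. ∎

**Proof of Corollary B.** By Theorem A, $X$ has a simply connected cover $\tilde X$. Apply Section 3 with $U=X$. By (C), $\tilde X$ is proper and geodesic.

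Let $\nu$ be an optimal plan on $\tilde X$ with absolutely continuous marginals. Its support is monotone, and is an increasing union of countably many compact families. By Lemmas 3.1 and 2.1, $\nu$ is concentrated on a set on which $e_0$ is injective. Hence $\tilde X$ is essentially non-branching.

The space $\tilde X$ is locally isomorphic to $X$, so it satisfies CD(K,N) locally. The globalization theorem [CMi, L] states that a complete, essentially non-branching length space with locally finite measure of full support is CD(K,N) if it is so locally. This proves (1).

If $K>0$, then $\tilde X$ is compact by the Bonnet–Myers theorem [St], so $\pi_1(X)$ is finite. If $K=0$, the Bishop–Gromov inequality [St] gives $\tilde m(B_s(o))\le s^N\tilde m(B_1(o))$ for $s\ge1$. Given finitely many deck transformations, the group elements of word length at most $k$ carry a fixed small ball to disjoint balls inside a ball of radius $O(k)$. So there are $O(k^N)$ such elements. This proves (2).

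Both assertions in (3) hold for every compact semi-locally simply connected geodesic space; see [BH, I.8.11] and [SW1, Theorem 2.1]. ∎

## 6. Proof of Theorem C

Now let $X$ be essentially non-branching and MCP(K,N). Since $X$ is proper, $\operatorname{Iso}(X)$ is locally compact and second countable. By the Gleason–Yamabe theorem [MZ], it suffices to find a neighbourhood of the identity that contains no nontrivial subgroup.

We use Kell's measure rigidity theorem [K] in the following form: two measures that both make $(X,d)$ an essentially non-branching MCP space are mutually absolutely continuous. It follows that every isometry preserves the measure class of $m$.

The maps $\omega\mapsto(\mathrm{id}\times g)_\#\omega$ therefore form a measurable isometric representation of $\operatorname{Iso}(X)$ on the separable Banach space $L^1(m\otimes m)$, viewed as a space of measures. Such a representation of a locally compact group is strongly continuous. So for each probability measure $\omega\ll m\otimes m$,
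$$\|(\mathrm{id}\times g)_\#\omega-\omega\|_{TV}\to0\quad\text{as }g\to e.\tag{6}$$

Let $H$ be a nontrivial compact subgroup, with Haar probability measure $\lambda$. Define
$$F(x,y)=\int_H\operatorname{sgn}\bigl(d(x,y)-d(x,hy)\bigr)\,d\lambda(h),\qquad\chi_H=\mathbf 1_{\{F>0\}}.$$

**Step 1: if $d(x,z)=d(x,y)+d(y,z)$, then**
$$\chi_H(x,y)+\chi_H(y,z)\le\chi_H(x,z).\tag{7}$$

Put $a(h)=d(x,y)-d(x,hy)$ and $b(h)=d(y,z)-d(y,hz)$. Estimating $d(x,hz)$ through $hy$ and through $y$ gives
$$d(x,z)-d(x,hz)\ge\max\{a(h),b(h)\}.$$
Hence $F(x,z)\ge\max\{F(x,y),F(y,z)\}$.

Estimating $d(x,z)$ through $hy$ gives $a(h)\le-b(h^{-1})$. Since $\lambda$ is invariant under inversion, $F(x,y)+F(y,z)\le0$. So at most one of these two numbers is positive, and if one is, then $F(x,z)>0$. This is (7).

**Step 2: there is $q_H\in[1/3,1/2]$ such that, for $m\otimes m$-almost every $(x,y)$,**
$$\int_H\chi_H(x,gy)\,d\lambda(g)=q_H.\tag{8}$$

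If an isometry $h$ moves a point $w$, its fixed set lies in the bisector of $w$ and $hw$. That set is null by (U2). Thus for $g\ne h$ we have $gy\ne hy$ for almost every $y$. By (U2) again, $d(x,gy)\ne d(x,hy)$ for almost every $(x,y)$.

Put $u(h)=d(x,hy)$. By Fubini's theorem, the following holds for almost every $(x,y)$. If $H$ is finite, then $u$ is injective. If $H$ is infinite, then $u_\#\lambda$ has no atoms.

By invariance of $\lambda$,
$$F(x,gy)=\int_H\operatorname{sgn}(u(g)-u(h))\,d\lambda(h).$$
The set of $g$ for which this is positive has measure $\lfloor n/2\rfloor/n$ if $|H|=n$, and measure $1/2$ if $H$ is infinite. This proves (8).

**Step 3: conclusion.**

Choose $x$ and $z$ independently from the normalized measure $\mu$ on a fixed ball. By (U1), they almost surely have a unique midpoint $y$, which depends measurably on $(x,z)$.

For fixed $x$, the law of $y$ is the time-$1/2$ marginal of the optimal plan from $\mu$ to $\delta_x$. It is absolutely continuous by Fact 1. The same holds for fixed $z$. So the laws $\omega_1,\omega_2,\omega_3$ of $(x,y)$, $(y,z)$, $(x,z)$ are all absolutely continuous with respect to $m\otimes m$. They do not depend on $H$.

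By (6), there is a compact neighbourhood $V$ of the identity such that
$$\|(\mathrm{id}\times g)_\#\omega_i-\omega_i\|_{TV}\le\tfrac1{10}\qquad(g\in V,\ i=1,2,3).$$
Suppose $V$ contains a nontrivial subgroup, and let $H\subset V$ be its closure. Integrating (8) against $\omega_i$ gives
$$\Bigl|\int\chi_H\,d\omega_i-q_H\Bigr|\le\tfrac1{10}.$$
Taking expectations in (7) now yields $2(q_H-\frac1{10})\le q_H+\frac1{10}$, that is, $q_H\le\frac3{10}$. This contradicts $q_H\ge\frac13$. ∎
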